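\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{The Euler classes of taut foliations on Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact irreducible $3$-manifold with incompressible toroidal boundary. We show that, on almost every Dehn filling of $X$, the Euler class of every taut foliation is a signed sum of the cores of the filling tori plus a class of dual Thurston norm at most one in $X$. Nothing is assumed about the position of the cores with respect to the foliation. It follows that these fillings have a uniformly bounded number of Euler classes, and that almost no filling has a taut foliation with vanishing Euler class. For knots, and for links such as the Whitehead link, we also obtain a formula valid for all slopes. For example, the taut foliations on any surgery along a knot of genus $g\ge 1$ have at most $8g-1$ Euler classes.
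\end{abstract}

\maketitle

\section{Introduction}

The Euler class is the most basic invariant of a taut foliation, yet little is known about the values it can take. This paper gives a new restriction on these values, which holds on almost every Dehn filling of a given manifold.

Let $\mc F$ be a cooriented taut foliation of a closed oriented $3$-manifold $M$. Its Euler class $e(\mc F)\in H^2(M;\Z)$ is subject to two classical conditions. The first is that it is divisible by two. The second is due to Thurston \cite{Thu}. Write $\chi_-(S)$ for the sum of $-\chi$ over the components of a surface $S$ other than spheres and disks.

\begin{theorem}[Thurston's Inequality]\label{thm: thurston}
Every closed oriented surface $S\subset M$ satisfies $|\langle e(\mc F),[S]\rangle|\le\chi_-(S)$.
\end{theorem}

In other words, $e(\mc F)$ has dual Thurston norm at most one. Thurston's \emph{Euler class-one Conjecture} predicted that, on a hyperbolic manifold, every even class of norm one is realised by a taut foliation. Gabai proved this, over the reals, for the vertices of the dual unit ball. Counterexamples to the general statement were found by Yazdi and Gabai--Yazdi \cite{Yaz20,GY}, and later by Liu \cite{Liu}. At present there is not even a conjectural description of the realisable classes \cite{Yaz26}, and Cigna \cite{Cig} asks which further properties they must have.

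\bigskip

We study this question on families of Dehn fillings. Let $X$ be a compact, connected, oriented and irreducible $3$-manifold whose boundary consists of incompressible tori $T_1,\dots,T_k$, with $k\ge1$. For a multislope $\alpha=(\alpha_1,\dots,\alpha_k)$, let $X(\alpha)$ be the corresponding filling, let $K_1,\dots,K_k$ be the cores of the filling tori, and let $\iota:H_1(X)\to H_1(X(\alpha))$ be induced by inclusion. We regard Euler classes as elements of $H_1$ through Poincar\'e duality.

Let $A(X)$ be the set of classes $a\in H_1(X)\cong H^2(X,\partial X)$ such that
\[
|\langle a,S\rangle|\le\chi_-(S)\qquad\text{and}\qquad\langle a,S\rangle\equiv\chi(S)\pmod 2
\]
for every properly embedded oriented surface $S\subset X$ whose boundary curves are essential in $\partial X$. This is a finite set. We say that a property holds for \emph{almost every} $\alpha$ if, among the multislopes with all $\alpha_i$ of length at most $N$, the proportion having the property tends to one as $N\to\infty$. Our main result follows from Theorem \ref{thm: main} and Lemma \ref{lemma: generic}.

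\begin{theorem}\label{thm: main intro}
For almost every $\alpha$, every taut foliation $\mc F$ of $X(\alpha)$ satisfies
\begin{equation}\label{eq: main}
e(\mc F)=\iota(a)\pm[K_1]\pm\dots\pm[K_k]
\end{equation}
for some $a\in A(X)$ and some choice of signs.
\end{theorem}

Hence at most $2^k|A(X)|$ classes are realised on such a filling. By contrast, the two classical conditions are unaffected by adding twice a torsion class, and the torsion of $H_1(X(\alpha))$ is unbounded. Formula (\ref{eq: main}) is what a direct computation gives when the cores are transverse to $\mc F$, as in work of Hu \cite{Hu}. The point of the theorem is that it applies to all taut foliations.

For knot exteriors, and for exteriors of links with vanishing linking numbers, Theorem \ref{thm: split} gives a version of (\ref{eq: main}) with no exceptional slopes. Here is a special case.

\bigskip

\noindent\textbf{Corollary \ref{cor: knots}.} \textit{Let $M$ be the $p/q$-surgery on a knot of genus $g\ge1$ in $S^3$, let $\mu$ be the meridian of the knot, and let $qq^*\equiv1\pmod p$. The Euler class of a taut foliation of $M$ is either $a\mu$ with $|a|\le 2g-1$, or $(a\pm q^*)\mu$ with $a$ odd and $|a|\le2g-1$. In particular, it takes at most $8g-1$ values.}

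\bigskip

The zero class is of special interest. A rational homology sphere with a taut foliation of Euler class zero has left-orderable fundamental group \cite{BH}, and Yazdi asked which manifolds with positive first Betti number have such a foliation \cite{Yaz20}. Particular manifolds that have taut foliations, but none of Euler class zero, were found in \cite{BGHM,FLY,Xie}. We show that the absence of the zero class is typical, and that it persists in covers of bounded degree.

\bigskip

\noindent\textbf{Theorem \ref{thm: zero}.} \textit{Fix $n\ge1$. For almost every $\alpha$, no cover of $X(\alpha)$ of degree at most $n$ has a taut foliation with vanishing integral Euler class.}

\bigskip

Similarly, the Euler class-one Conjecture with integer coefficients fails on almost every filling of a hyperbolic $X$ with $b_1(X)>k$; see Corollary \ref{cor: class one}.

These results are necessary conditions, and we do not determine which elements of $A(X)$ occur. Moreover, the cores are torsion in homology for the multislopes covered by Theorem \ref{thm: main}, so the new information concerns the integral Euler class. We have not been able to treat the remaining multislopes for a general $X$. In view of the J\o rgensen--Thurston description of hyperbolic manifolds of bounded volume, a uniform bound for them would answer the following question.

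\begin{question}
Is the number of Euler classes of taut foliations on a closed hyperbolic $3$-manifold bounded in terms of its volume?
\end{question}

The proof uses the positive and the negative contact structure approximating $\mc F$ at the same time. We make the cores Legendrian in each of them. If the two contact framings differ by a single twist, then a parity argument and the adjunction inequality in $M\times[-1,1]$ force (\ref{eq: main}). We then show that such framings are attained on almost every filling. This second step builds on ideas of Colin--Giroux--Honda \cite{CGH} and Hatcher \cite{Hat}, as explained in Section \ref{sec: previous}.

\bigskip

\noindent\textbf{Structure of the paper.} Section \ref{sec: background} collects the material we need on foliations, contact structures and slopes. In Section \ref{sec: legendrian} we compute the Euler class from a pair of Legendrian links. In Section \ref{sec: thickening} we construct such a pair and prove Theorem \ref{thm: main intro}. Section \ref{sec: split} deals with knots and with the Whitehead link. Section \ref{sec: previous} compares our results and methods with earlier ones. Theorem \ref{thm: zero} is proved in Section \ref{sec: zero}.

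\bigskip

\noindent\textbf{Notation.} The manifold $X$ is always as above, and $M=X(\alpha)=X\cup V_1\cup\dots\cup V_k$, where $V_i$ is a solid torus with oriented core $K_i$. Homology has integer coefficients unless otherwise stated, and $\langle a,S\rangle$ is the algebraic intersection number of a $1$-cycle with a surface.

We fix a basis $m_i,l_i$ of $H_1(T_i)$ with $m_i\cdot l_i=1$, and call its elements the \emph{coordinate slopes}. Lengths and distances in $H_1(\partial X;\R)$ refer to the Euclidean norm $|\cdot|$ in this basis. A slope is identified with either of its primitive vectors. We set
\[
\Lambda_\alpha=\R\alpha_1\oplus\dots\oplus\R\alpha_k,\qquad L_0=\ker\big(H_1(\partial X;\R)\to H_1(X;\R)\big).
\]
Both subspaces are Lagrangian for the intersection form of $\partial X$.

\section{Taut foliations and contact structures}\label{sec: background}

\begin{definition}[Taut foliation]
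Our foliations are cooriented, and have smooth leaves and a continuous tangent plane field. A foliation is \emph{taut} if a closed transversal passes through every point and no leaf is a sphere.
\end{definition}

The next theorem is due to Eliashberg--Thurston \cite{ET}, and in this regularity to Bowden \cite{Bow} and Kazez--Roberts \cite{KR}.

\begin{theorem}\label{thm: ET}
Let $\mc F$ be a taut foliation of $M$. There are a positive contact structure $\xi_+$ and a negative contact structure $\xi_-$, both tight and homotopic to $T\mc F$, and a symplectic form which makes $M\times[-1,1]$ a weak filling of $(M,\xi_+)\sqcup(\overline M,\xi_-)$.
\end{theorem}

Let $W$ be a weak symplectic filling of a possibly disconnected contact manifold $(\partial W,\xi)$. The complex line bundle $\det TW$ restricts to $\xi$ on the boundary. If $\Sigma\subset W$ is a properly embedded oriented surface with Legendrian boundary, let $\tb(\Sigma)$ be its self-intersection number relative to the contact framing. Let $\rot(\Sigma)$ be the Chern number of $\det TW|_\Sigma$ relative to the tangent field of $\partial\Sigma$. The following inequality is well known, compare \cite{MR}. We recall the proof because we need it for links meeting two components of $\partial W$.

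\begin{lemma}\label{lemma: bennequin}
If $\Sigma$ is connected and has non-empty boundary, then $\tb(\Sigma)+|\rot(\Sigma)|\le-\chi(\Sigma)$, and the two sides have the same parity.
\end{lemma}
\begin{proof}
Take the boundary sum of $\Sigma$ with the Seifert surface of a local Legendrian trefoil with $\tb=1$ and $\rot=0$. This adds $2$ to both sides, so we may assume that $\Sigma$ has genus $g\ge1$. Attach a Weinstein handle along each of the $n$ components of $\partial\Sigma$. The result is a weak filling \cite{EH02}, and it embeds in a closed symplectic manifold with $b_2^+>1$ \cite{Eli,Etn}. There $\Sigma$ closes up to a surface $\widehat\Sigma$ with $\widehat\Sigma^2=\tb(\Sigma)-n$ and $|\langle c_1,\widehat\Sigma\rangle|=|\rot(\Sigma)|$. The adjunction inequality $\widehat\Sigma^2+|\langle c_1,\widehat\Sigma\rangle|\le2g-2$ holds whatever the sign of $\widehat\Sigma^2$ \cite{OS}. Its left-hand side is even because $c_1$ is characteristic.
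\end{proof}

\subsection{Slopes}
Orient $\alpha_i$ as the positive meridian of $K_i$. A \emph{framing} of $K_i$ is a class $t\in H_1(T_i)$ homologous to $K_i$ in $V_i$. The framing $t+\alpha_i$ has one more right-handed twist than $t$. Every slope other than $\alpha_i$ is proportional to $t+s\alpha_i$ for a unique $s\in\Q$, and we order these slopes according to $s$. Two slopes are \emph{neighbours} if they have intersection number $\pm1$.

\begin{definition}[Parents]
A non-coordinate slope $d$ can be written uniquely as $d'+d''$, where $d'$ and $d''$ are neighbours lying in the same closed quadrant as $d$. These are the \emph{parents} of $d$. We write $I(d)$ for the closed interval of slopes which contains $d$ and has the parents as endpoints.
\end{definition}

The slopes in $I(d)$ are the vectors $ud'+vd''$ with $u,v\ge0$. So the parents are shorter than $d$, and every slope in the interior of $I(d)$, other than $d$, is longer than $d$. All the neighbours of $d$ lie in $I(d)$.

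\subsection{Convex surfaces}
We use the following standard facts about a tight positive contact structure $\xi$. Unless another source is given, see \cite{Gir} and \cite[Sections 3 and 4]{Hon00}. Dividing sets are denoted by $\Gamma$.

\begin{enumerate}
\item[(C1)] A closed surface can be perturbed to be convex. So can a surface with Legendrian boundary along which $\xi$ twists non-positively. A multicurve on a convex surface, transverse to $\Gamma$, can be made Legendrian without changing $\Gamma$ if all its complementary regions meet $\Gamma$. Its twisting is then $-\frac12$ times the number of its intersections with $\Gamma$. If two convex surfaces meet along a Legendrian corner, the endpoints of their dividing arcs alternate, and rounding the corner joins each endpoint to the next one.

\item[(C2)] A convex sphere has connected dividing set. On any other convex surface, no closed dividing curve bounds a disk in the surface or a compressing disk.

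\item[(C3)] Let $\delta$ be an arc crossing three strands $1,2,3$ of $\Gamma$. Call the two sides of $\delta$ left and right, so that the strands have ends $1L,1R$, and so on. Attaching a \emph{bypass} along $\delta$ isotopes the surface to a new convex surface, on which the three strands are replaced by arcs joining
\[
1L\text{ to }2L,\qquad 2R\text{ to }3R,\qquad 1R\text{ to }3L.
\]
Which side of $\delta$ is called left depends only on the direction of $\delta$ and on the side of the surface containing the bypass.

A boundary-parallel dividing arc on a convex surface $S$ with Legendrian boundary yields a bypass along the adjacent part of $\partial S$, unless $S$ is a disk with a single dividing arc. If that boundary component has twisting $-1$, the two ends of $\delta$ coincide; this is allowed.

\item[(C4)] If the move in (C3) leaves the dividing set of a convex sphere connected, then the corresponding bypass exists in a collar of the sphere \cite{Hon02}.

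\item[(C5)] Let $S$ be convex with Legendrian boundary, and let $S_\pm$ be the two sides of $\Gamma$. The Euler number of $\xi|_S$, relative to the tangent field of $\partial S$, is $\chi(S_+)-\chi(S_-)$.

\item[(C6)] Suppose that $\partial V_i$ is convex with two dividing curves, of slope $d$. Then $d\ne\alpha_i$, and every slope less than $d$ is realised in the same way by a concentric solid torus in $V_i$. A bypass attached from the outside, along a curve of slope $s$, replaces $d$ by the last neighbour of $d$ met on going from $d$ to $s$ in the increasing direction.

If $d$ is a framing, then $V_i$ is a standard neighbourhood of a Legendrian core with contact framing $d$. In this case $\partial V_i$ can be ruled by Legendrian curves of any slope other than $d$. Their tangent field extends to a nonvanishing section of $\xi|_{V_i}$ tangent to the core; see also \cite{EH05}.
\end{enumerate}

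For negative contact structures, the order on slopes in (C6) is reversed.

\section{Euler classes and Legendrian links}\label{sec: legendrian}

Let $\mc F$ be a taut foliation of $M=X(\alpha)$, and let $\xi_\pm$ and $W=M\times[-1,1]$ be given by Theorem \ref{thm: ET}. Fix an isomorphism between $\det TW$ and the pullback of $T\mc F$. This identifies both $\xi_+$ and $\xi_-$ with $T\mc F$ as bundles. We are free to isotope $\xi_+$ and $\xi_-$ independently, since an isotopy of one end extends over $W$.

Let $\sigma=(\sigma_1,\dots,\sigma_k)$ be a homotopy class of trivialisations of $T\mc F$ over the solid tori $V_i$. The zero set of a generic extension of $\sigma$ defines a class $r(\sigma)\in H_1(X)$ with
\[
\iota(r(\sigma))=e(\mc F).
\]
The choices for $\sigma_i$ form an affine copy of $\Z$, normalised so that replacing $\sigma_i$ with $\sigma_i+1$ adds $\alpha_i$ to $r(\sigma)$.

\begin{definition}[Legendrian pair]
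A \emph{Legendrian pair} is a choice of isotopies of $\xi_+$ and $\xi_-$ after which every $K_i$ is Legendrian for both, with standard neighbourhood $V_i$. Its \emph{data} are the contact framings $t_i^\pm$ and the trivialisations $\sigma_i^\pm$ given by the tangent field of $K_i$ in $\xi_\pm$.
\end{definition}

Stabilising $K_i$ in $\xi_+$ replaces $(t_i^+,\sigma_i^+)$ with $(t_i^+-\alpha_i,\sigma_i^+\pm1)$. Stabilising it in $\xi_-$ replaces $(t_i^-,\sigma_i^-)$ with $(t_i^-+\alpha_i,\sigma_i^-\pm1)$. In both cases either sign can be chosen.

\begin{definition}[Coherent surface]
A properly embedded oriented surface in $X$ is \emph{coherent} if it has no sphere components and meets each $T_i$ in a possibly empty family of consistently oriented essential curves.
\end{definition}

Any surface can be made coherent without changing its homology class or increasing $\chi_-$. To do so, cap off the inessential boundary curves, discard the spheres, and tube together adjacent boundary curves of opposite orientation. A coherent surface has no disk components, because $\partial X$ is incompressible.

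The next lemma is a Bennequin inequality in which we may choose, separately on each torus, which contact structure to use.

\begin{lemma}\label{lemma: mixed}
Given a Legendrian pair, let each $(t_i,\sigma_i)$ be either $(t_i^+,\sigma_i^+)$ or $(t_i^-,\sigma_i^-)$. Let $S$ be a connected coherent surface with non-empty boundary, having no boundary curve of slope $t_i$ on $T_i$. Then
\[
|\langle r(\sigma),S\rangle|\le-\chi(S)+\sum_i|\langle t_i,S\rangle|,
\]
and the two sides have the same parity.
\end{lemma}
\begin{proof}
Let $\eta_i=\pm1$ record the choice made for $i$. By (C6), we can arrange that $\partial S\cap T_i$ consists of Legendrian rulings for $\xi_{\eta_i}$. Let $\Sigma\subset W$ be the graph of a function $S\to[-1,1]$ which equals $\eta_i$ on $\partial S\cap T_i$ and sends the interior to $(-1,1)$.

The normal field of $S$ in $M$ is a nonvanishing normal field of $\Sigma$. So $\tb(\Sigma)$ is the total twisting of the contact planes along $\partial S$, measured in the boundary orientation of $W$. Both contact structures are positive in this orientation, and (C1) gives $\tb(\Sigma)=-\sum_i|\langle t_i,S\rangle|$. By (C6), $\rot(\Sigma)=\langle r(\sigma),S\rangle$. Now apply Lemma \ref{lemma: bennequin}.
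\end{proof}

\begin{lemma}\label{lemma: gap one}
If $t_i^-=t_i^++\alpha_i$, then $\sigma_i^-=\sigma_i^+-\epsilon_i$ for some $\epsilon_i\in\{\pm1\}$.
\end{lemma}
\begin{proof}
Consider the annulus $K_i\times[-1,1]$ with the normal field $t_i^+$. At the upper end this field is the contact framing. At the lower end the contact framing has one more twist, which is left-handed in $\overline M$. So the annulus has $\tb=-1$, while its rotation number is $\pm(\sigma_i^+-\sigma_i^-)$. By Lemma \ref{lemma: bennequin}, this number is odd and has absolute value at most one.
\end{proof}

\begin{proposition}\label{prop: formula}
Suppose that a Legendrian pair has $t_i^-=t_i^++\alpha_i$ for all $i$ in a set $J$, and put
\[
a=r(\sigma^+)+\sum_{i\in J}\epsilon_it_i^+\in H_1(X).
\]
Let $S$ be a coherent surface with $\partial S\subset\bigcup_{i\in J}T_i$. Then $\langle a,S\rangle\equiv\chi(S)\pmod2$. If no boundary curve of $S$ has slope $\alpha_i$, then also $|\langle a,S\rangle|\le-\chi(S)$.
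\end{proposition}
\begin{proof}
We may assume that $S$ is connected. If it is closed, then $\langle a,S\rangle=\langle e(\mc F),S\rangle$ and the claims are the two classical conditions. So suppose $\partial S\ne\emptyset$.

For $i\in J$ and any integer $n_i$, consider
\[
(t_i,\sigma_i)=(t_i^++n_i\alpha_i,\ \sigma_i^+-\epsilon_in_i).
\]
If $n_i\le0$, these data are obtained by stabilising $K_i$ in $\xi_+$. If $n_i\ge1$, Lemma \ref{lemma: gap one} shows that they are obtained by stabilising $K_i$ in $\xi_-$, a total of $n_i-1$ times. For $i\notin J$, keep the data $(t_i^+,\sigma_i^+)$. Lemma \ref{lemma: mixed} therefore applies to every choice of the $n_i$ for which no $t_i$ is a slope of $\partial S$. Moreover, for every choice,
\[
a=r(\sigma)+\sum_{i\in J}\epsilon_it_i .
\]
The congruence follows at once.

Suppose now that $\langle\alpha_i,S\rangle\ne0$ whenever $S$ meets $T_i$. We can then choose the $n_i$ so that $\epsilon_i\langle t_i,S\rangle<0$ for all these $i$, and we get
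\[
\langle a,S\rangle=\langle r(\sigma),S\rangle-\sum_i|\langle t_i,S\rangle|\le-\chi(S).
\]
The same argument applies to $S$ with the opposite orientation.
\end{proof}

\section{Thickening the filling tori}\label{sec: thickening}

In order to use Proposition \ref{prop: formula}, we need Legendrian cores with large contact framings. By (C6), it is enough to find convex tori $\partial V_i$ whose dividing slopes are shorter than the $\alpha_i$. The next result locates the multislopes for which this can fail.

\begin{proposition}\label{prop: thickening}
There are a constant $C$ and a finite set $\mc L$ of rational isotropic subspaces of $H_1(\partial X;\R)$, depending only on $X$ and the chosen bases, with the following property. Any tight contact structure, positive or negative, on any filling $X(\alpha)$ can be isotoped so that each $T_i$ is convex with two dividing curves, of slope $d_i$, where $d=(d_1,\dots,d_k)$ satisfies
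\[
\dist(d,\Lambda_\alpha)\le C\qquad\text{and}\qquad\dist(d,L)\le C\ \text{ for some }L\in\mc L.
\]
\end{proposition}

The plan is to make the dividing set as simple as possible on a fixed Heegaard surface of $X$, and then to cut the handlebody into a ball. Minimality forces the dividing curve of the ball to spiral around a bounded number of short loops. These loops behave like the boundaries of the disks of a normal surface with boundary close to $2d$, and the boundaries of compatible normal surfaces span an isotropic subspace.

By reversing the orientation of $X$, it is enough to treat a positive contact structure $\xi$. Throughout the proof, $O(1)$ denotes a quantity bounded independently of $\alpha$ and $\xi$.

\subsection{Minimal dividing sets}
Among all isotopies of $\xi$ making each $T_i$ convex with two dividing curves, choose one which minimises $\sum_i|d_i|$. Such isotopies exist, because the cores can be made Legendrian.

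\begin{lemma}\label{lemma: near alpha}
We have $\dist(d_i,\R\alpha_i)\le1$ for all $i$.
\end{lemma}
\begin{proof}
This is clear if $d_i$ is a coordinate slope. Otherwise $\alpha_i\in I(d_i)$. Indeed, if not, one parent of $d_i$ would be less than $d_i$, and (C6) would contradict minimality. So $\pm\alpha_i=ud_i'+vd_i''$ with $u,v\ge0$, and $|\alpha_i\cdot d_i|=|u-v|\le|\alpha_i|$. The distance in question is $|\alpha_i\cdot d_i|/|\alpha_i|$.
\end{proof}

Fix once and for all a Heegaard surface $\Sigma$ of $X$. On one side of $\Sigma$ lies a collar of $\partial X$ with $1$-handles attached, and on the other side lies a handlebody $H$. Let $F\subset H$ be a system of disks cutting $H$ into a single ball $B$.

Identify $T_i$ with $\R^2/\Z^2$ using the chosen basis, and place the feet of the $1$-handles in a small disk $D_i$ around the origin. Then $\Sigma$ is the union of the punctured tori $T_i^\circ=T_i-D_i$, of the disks $D_i$ minus the feet, and of one \emph{tube} $S^1\times[0,1]$ for each $1$-handle.

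Isotope $\partial F$ to meet each tube in a non-empty family of vertical arcs, and each $T_i^\circ$ in two non-empty families of arcs running alongside the two coordinate axes. These arcs cut each tube into rectangular \emph{strips}. They cut $T_i^\circ$ into strips and one \emph{octagon}, which is the unit square with its corners removed.

\begin{definition}[Model dividing sets]
If $d_i$ is not a coordinate slope, draw two straight curves of slope $d_i$ on $T_i$, one of them through the origin. Draw $D_i$ and the strips so thin that the curves meet $D_i$ in a single arc, which joins two opposite corners of the octagon. Replace this arc with one passing once through each foot, chosen in advance for each of the two pairs of opposite corners. If $d_i$ is a coordinate slope, use any fixed pair of curves of that slope which together pass once through each foot.

Remove the feet and join the loose ends across each tube $h$ by two parallel arcs making $n_h$ half twists. These meet each vertical arc $|n_h|$ times. We call the resulting multicurve $\Gamma(d,n)\subset\Sigma$.
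\end{definition}

Make the cores of the $1$-handles Legendrian, with endpoints on the dividing curves of the tori, and add their standard neighbourhoods to the $V_i$. This shows that $\xi$ can be isotoped to make $\Sigma$ convex with dividing set $\Gamma=\Gamma(d,n)$, for some $n$. Keeping $d$ fixed, choose the isotopy to minimise $\sum_h|n_h|$.

A \emph{long side} is an arc in which $\partial F$ meets a tube, or meets a $T_i^\circ$ for which $d_i$ is not a coordinate slope. Only $O(1)$ points of $\Gamma\cap\partial F$ lie outside the long sides.

\begin{lemma}\label{lemma: no bypass}
No bypass in $H$ is attached to $\Sigma$ along an arc contained in a long side, or along a parallel copy of such an arc.
\end{lemma}
\begin{proof}
Suppose first that the side lies in a tube $h$. Consecutive turns of the dividing arcs join the $j$-th point of the side to the $(j+2)$-th. Depending on the sign of $n_h$, the move in (C3) has one of two effects. Either it closes up one turn into a curve bounding the co-core of the handle, which contradicts (C2). Or it produces two spanning arcs with $|n_h|-2$ half twists, which contradicts the choice of $n$.

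Suppose now that the side lies in $T_i^\circ$. Attach the bypass, and then compress the new convex surface along the co-cores of the $1$-handles, whose boundaries still meet the dividing set twice. We obtain convex tori with the original dividing sets, except that the move in (C3) has been performed on $T_i$ along a coordinate slope. This slope is not interior to $I(d_i)$, so by (C6) the new dividing slope is a parent of $d_i$. This contradicts the choice of $d$.
\end{proof}

\subsection{The dividing curve of the ball}
As $\Sigma-\partial F$ is connected, (C1) lets us make $\partial F$ Legendrian and $F$ convex. By (C2), the dividing set of $F$ consists of arcs. Cut $H$ along $F$ and round the corners. The sphere $\partial B$ is made of $\Sigma-\partial F$ and two copies $F^\pm$ of $F$, and its dividing set is a single curve $\Gamma_B$. On $\Sigma-\partial F$ this curve agrees with $\Gamma$. On $F^\pm$ it is obtained from the dividing set of $F$ by sliding every endpoint to the next point of $\Gamma\cap\partial F$, in one direction for $F^+$ and in the other for $F^-$.

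\begin{definition}[Gates and pieces]
On each long side, the points of $\Gamma$ other than the first and the last, if there are any, form a \emph{long gate}. Every other point of $\Gamma\cap\partial F$ is a gate by itself. Each gate appears twice on $\partial B$, and we treat the two copies as different gates. The gates cut $\Gamma_B$ into arcs called \emph{pieces}. A piece is \emph{regular} if both its ends are on long gates and it lies in a component of $F^\pm$, in a strip or in an octagon.
\end{definition}

There are $O(1)$ gates and $O(1)$ irregular pieces.

No regular piece has both ends on the same gate. In strips and octagons this holds by construction. In $F^\pm$, an outermost such piece would come from a boundary-parallel dividing arc of $F$. Since we left out the first and last points of the long side, the resulting bypass would be attached along that side, against Lemma \ref{lemma: no bypass}.

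Consequently, the regular pieces joining two given gates through a given region are parallel and consecutive. We call such a family a \emph{band}, and we regard each irregular piece as a band too. Collapsing gates to switches and bands to branches gives a train track $\tau\subset\partial B$, which carries $\Gamma_B$ with some vector of weights $w$. As there are $O(1)$ bands, there are finitely many combinatorial possibilities for $\tau$, including the regions and sides to which its branches and switches belong.

\begin{lemma}\label{lemma: spiral}
Let $x_1,\dots,x_s$ be the points of a gate, in their order along $\partial F$. For one of its orientations, $\Gamma_B$ visits them in the cyclic order
\[
x_1,x_3,x_5,\dots,x_6,x_4,x_2 .
\]
\end{lemma}
\begin{proof}
Consider three consecutive points of the gate, labelled $1,2,3$ as in (C3) for a bypass inside $B$. Since $\Gamma_B$ is a simple closed curve on a sphere, the rest of it joins the six ends in one of two ways:
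\[
\{1R\,3L,\ 1L\,2L,\ 2R\,3R\}\qquad\text{or}\qquad\{1L\,3R,\ 1R\,2R,\ 2L\,3L\}.
\]
In the second case the move in (C3) leaves the curve connected. Push the attaching arc slightly into $\Sigma-\partial F$. Then (C4) gives a bypass forbidden by Lemma \ref{lemma: no bypass}. So the first case always holds.

Orient $\Gamma_B$ to cross $x_1$ from left to right. It then crosses all the odd points in this direction, and all the even points in the other. What we have just shown is that the cyclic order of three consecutive points is $(x_j,x_{j+2},x_{j+1})$ for $j$ odd, and $(x_j,x_{j+1},x_{j+2})$ for $j$ even. Assume by induction that $x_1,\dots,x_{j+1}$ are ordered as claimed. Then the oriented arc from the odd one to the even one among $x_j,x_{j+1}$ contains no other of these points. In both cases $x_{j+2}$ lies on that arc, which completes the induction.
\end{proof}

Recall Thurston's skew form on the weights of a train track \cite[Section 3.2]{PH}. On each side of each switch, order the ends of the branches by the boundary orientation of the region lying on that side, and set
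\[
\omega(u,v)=\frac12\sum_{\text{sides of switches}}\ \sum_{b<b'}(u_bv_{b'}-u_{b'}v_b).
\]
If $u$ and $v$ are the weights of two closed train paths, drawn in general position, then $\omega(u,v)$ is a signed count of the points where one crosses the other. We identify a closed train path with its weights.

\begin{lemma}\label{lemma: loops}
There are closed train paths $\gamma_j$ on $\tau$, each of length $O(1)$, such that $\omega(\gamma_j,\gamma_l)=0$ for all $j,l$ and $w$ is at distance $O(1)$ from their span.
\end{lemma}
\begin{proof}
Orient $\Gamma_B$, and let $G$ be the number of gates. A \emph{return} is a subarc of $\Gamma_B$ which starts at a gate and ends at its next visit to that gate. It is \emph{short} if it has at most $G$ pieces. By Lemma \ref{lemma: spiral}, all but at most two of the returns to a gate go from some $x_j$ to $x_{j\pm2}$. Such a return crosses the gate in the same direction at its two ends, so its sequence of oriented bands is a closed train path. We call the other returns \emph{exceptional}.

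Suppose that two non-exceptional returns, starting at $x_j$ and $x_{j'}$, follow the same sequence of oriented bands. Then $j\equiv j'\pmod2$, and the strands starting between $x_j$ and $x_{j'}$ follow the same bands. By Lemma \ref{lemma: spiral}, the returns following a given sequence are therefore consecutive along $\Gamma_B$. Their union is one arc, which goes repeatedly around a closed train path. Short returns have $O(1)$ possible sequences, so the non-exceptional ones form $O(1)$ arcs of this kind.

Any $G$ consecutive pieces contain a short return, and only $O(1)$ returns are exceptional. So the arcs just described cover all but $O(1)$ pieces of $\Gamma_B$. Remove their overlaps and trim them to whole numbers of turns. We obtain $O(1)$ disjoint arcs $P_j\subset\Gamma_B$, where $P_j$ goes $N_j$ times around a closed train path $\gamma_j$ of length at most $G$, and
\[
w=\sum_jN_j\gamma_j+O(1).
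\]

Close up each $P_j$ by an arc running next to its initial gate. Since $P_j$ and $P_l$ are disjoint, the two closed paths cross only on these new arcs, and hence $O(N_j+N_l)$ times. Thus $N_jN_l|\omega(\gamma_j,\gamma_l)|=O(N_j+N_l)$. The integer $\omega(\gamma_j,\gamma_l)$ must then vanish when $N_j$ and $N_l$ both exceed a fixed constant. We discard the paths whose $N_j$ does not exceed it.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: thickening}]
The first inequality follows from Lemma \ref{lemma: near alpha}. For the second, we begin by reading $d$ from the weights.

Suppose that $d_i=(p,q)$ with $p\ge q>0$. The octagon of $T_i$ contains at most three regular bands. They go from the left side to the top, from the left side to the right side, and from the bottom to the right side. Given a vector of weights $u$, call their weights $x,y,z$ respectively, an absent band having weight zero, and put
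\[
\partial_iu=(x+y,\,x)\in H_1(T_i;\R).
\]
For the other non-coordinate slopes, define $x,y,z$ and $\partial_i$ by applying a symmetry of the square. For coordinate slopes put $\partial_i=0$. In all cases $\partial w=2d+O(1)$, where $\partial=(\partial_1,\dots,\partial_k)$.

Let $U$ be the space of vectors in the span of the $\gamma_j$ which satisfy the following linear conditions:
\begin{itemize}
\item[$(i)$] the bands given by irregular pieces have weight zero;
\item[$(ii)$] for any two long gates on a component of $F$, the bands joining them in $F^+$ and in $F^-$ have the same weight;
\item[$(iii)$] $x=z$ in every octagon.
\end{itemize}
The vector $w$ satisfies each condition up to an error $O(1)$. For $(ii)$, this is because the two systems of arcs differ by a shift of one step. For $(iii)$, it is because, in the case drawn above, $x$ and $z$ both equal $2q+O(1)$. By Lemma \ref{lemma: loops}, $w$ is also within $O(1)$ of the span of the $\gamma_j$. Only finitely many linear systems arise in this way, so $\dist(w,U)=O(1)$. Hence $d$ is within $O(1)$ of the rational subspace $L=\partial U$, for which there are finitely many possibilities.

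It remains to check that $L$ is isotropic. Let $u,u'\in U$. We have $\omega(u,u')=0$ by Lemma \ref{lemma: loops}, and we now compute the same number region by region. By $(i)$, only regular bands contribute. A strip has just one of them, so it contributes nothing. The contributions of $F^+$ and $F^-$ cancel by $(ii)$, because the two copies are oppositely oriented in $\partial B$. By $(iii)$, the octagon considered above, with its standard orientation, contributes
\[
\tfrac12\big[(xy'-yx')+(zy'-yz')\big]=xy'-yx'=-\,\partial_iu\cdot\partial_iu'.
\]
A symmetry of the square multiplies both ends of this equality by its determinant, so the equality holds for all slopes. Finally, the orientation that the octagons inherit from $\partial B$ agrees with that of $\partial X$ up to one global sign. Therefore $\sum_i\partial_iu\cdot\partial_iu'=0$.
\end{proof}

\subsection{Generic multislopes}
Add $L_0$ to the set $\mc L$, and define
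\[
\theta(\alpha)=\min\{\dist(v,L)\ |\ L\in\mc L,\ v\in\Lambda_\alpha,\ |v|=1\}\in[0,1].
\]
Suppose that a vector $v$ is within $\rho$ of both $\Lambda_\alpha$ and some $L\in\mc L$. Its projection to $\Lambda_\alpha$ is then within $2\rho$ of $L$, so that
\begin{equation}\label{eq: angle}
\theta(\alpha)\,|v|\le3\rho .
\end{equation}

\begin{theorem}\label{thm: main}
Let $C\ge1$ be as in Proposition \ref{prop: thickening}. If $\theta(\alpha)|\alpha_i|>3C$ for all $i$, then every taut foliation of $X(\alpha)$ satisfies (\ref{eq: main}) for some $a\in A(X)$.
\end{theorem}
\begin{proof}
The slope $\alpha_i$ is not a coordinate slope, and its parents are two consecutive framings $c_i$ and $c_i+\alpha_i$ of $K_i$. Apply Proposition \ref{prop: thickening} to $\xi_+$. By (\ref{eq: angle}), the dividing slopes satisfy $|d_i|<|\alpha_i|$. So $d_i$ is not interior to $I(\alpha_i)$, which means that
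\[
c_i\le d_i\le c_i+\alpha_i .
\]
By (C6), we can make the cores simultaneously Legendrian for $\xi_+$ with framings $t_i^+=c_i$. The same inequalities hold for the dividing slopes of $\xi_-$. Since the order in (C6) is now reversed, we obtain the framings $t_i^-=c_i+\alpha_i$.

Let $a$ be the class given by Proposition \ref{prop: formula} with $J=\{1,\dots,k\}$. Then
\[
e(\mc F)=\iota(r(\sigma^+))=\iota(a)-\sum_i\epsilon_i[K_i].
\]
Tubing boundary curves together does not change the Euler characteristic, so the parity condition for $a$ follows from the case of coherent surfaces.

Since $\theta(\alpha)>0$, no $\alpha_i$ lies in $L_0$. So the integral classes in $H_2(X,\partial X)$ which pair nontrivially with every $\alpha_i$ are projectively dense. Applying Proposition \ref{prop: formula} to coherent norm-minimising surfaces, we see that $|\langle a,\cdot\rangle|$ is at most the Thurston norm on these classes. By continuity this holds on all classes, and $a\in A(X)$.
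\end{proof}

Let $\ell(\alpha)$ be the least length of a framing of any of the cores. Note that $\ell(\alpha)\le|\alpha_i|$ for all $i$. The next lemma completes the proof of Theorem \ref{thm: main intro}.

\begin{lemma}\label{lemma: generic}
For every $R$, almost every $\alpha$ satisfies $\theta(\alpha)\ell(\alpha)>R$.
\end{lemma}
\begin{proof}
The function $\theta$ is defined and continuous on the space $(\R P^1)^k$ of real multislopes. We claim that its zero set has measure zero. Enlarge a given $L\in\mc L$ to a Lagrangian subspace, and let $P(z_1,\dots,z_k)$ be the determinant formed by a basis of $L$ and the vectors $m_i+z_il_i$. It is enough to show that this polynomial is not identically zero. If $v=\sum_ib_i(m_i+\sqrt{-1}\,l_i)$ lies in $L\otimes\mathbb C$, then so does $\bar v$, and
\begin{equation}\label{eq: positive}
0=v\cdot\bar v=-2\sqrt{-1}\sum_i|b_i|^2\,(m_i\cdot l_i).
\end{equation}
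Hence $v=0$, and $P(\sqrt{-1},\dots,\sqrt{-1})\ne0$.

The directions of primitive vectors are equidistributed. So the upper density of $\{\alpha\ |\ \theta(\alpha)\le\theta_0\}$ tends to zero with $\theta_0$. On the other hand, if $\ell(\alpha)\le R/\theta_0$, then some $\alpha_i$ lies on one of the finitely many lines $\alpha_i\cdot t=\pm1$, where $t$ is integral and $|t|\le R/\theta_0$. These multislopes have density zero.
\end{proof}

\section{Taut foliations on surgeries along knots and the Whitehead link}\label{sec: split}

Say that $X$ is \emph{homologically split} if each $T_i$ contains a slope $\lambda_i$ which is torsion in $H_1(X)$. This is automatic when $k=1$, and it holds for exteriors of links in $S^3$ with vanishing linking numbers. In this case $H_2(X,\partial X;\Q)$ is spanned by surfaces meeting at most one boundary torus. Let $A_0(X)$ be the finite set of classes $a\in H_1(X)$ with $|\langle a,S\rangle|\le\chi_-(S)$ for all such surfaces $S$.

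\begin{theorem}\label{thm: split}
Let $X$ be homologically split. For every $\alpha$, every taut foliation $\mc F$ of $X(\alpha)$ satisfies
\[
e(\mc F)=\iota(a)-\sum_i\epsilon_i[K_i]
\]
for some $a\in A_0(X)$ and $\epsilon_i\in\{0,\pm1\}$. If $\epsilon_i\ne0$, then $\langle a,S\rangle\equiv\chi(S)\pmod2$ for every coherent surface $S$ with $\partial S\subset T_i$.
\end{theorem}
\begin{proof}
When $\alpha_i\ne\lambda_i$, let $c_i$ be the framing with $c_i\le\lambda_i<c_i+\alpha_i$. By stabilising, we find Legendrian pairs with $t_i^+\le c_i$ and $t_i^-\ge c_i+\alpha_i$ for all these $i$. Among them, choose one for which the total number of twists between $t_i^+$ and $t_i^-$, summed over these $i$, is least. For each $i$, define $\sigma_i$ and $\epsilon_i$ by the first of the following cases that applies:
\begin{itemize}
\item[$(i)$] if $\alpha_i=\lambda_i$, take $\sigma_i=\sigma_i^+$ and $\epsilon_i=0$;
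\item[$(ii)$] if $t_i^+<c_i$, take $\sigma_i=\sigma_i^+$ and $\epsilon_i=0$;
\item[$(iii)$] if $t_i^->c_i+\alpha_i$, take $\sigma_i=\sigma_i^-$ and $\epsilon_i=0$;
\item[$(iv)$] otherwise $t_i^-=t_i^++\alpha_i$; take $\sigma_i=\sigma_i^+$, and $\epsilon_i$ as in Lemma \ref{lemma: gap one}.
\end{itemize}
The class $a=r(\sigma)+\sum_i\epsilon_it_i^+$ satisfies the required equation. On closed surfaces it is bounded by Theorem \ref{thm: thurston}. So let $S$ be a connected coherent surface with $\emptyset\ne\partial S\subset T_i$. Its boundary slope is $\lambda_i$, and $\langle a,S\rangle$ does not depend on the choices made on the other tori.

In case $(i)$, cap off $S$ with meridian disks of $V_i$ and apply Theorem \ref{thm: thurston}. In case $(iv)$, apply Proposition \ref{prop: formula} with $J=\{i\}$.

In case $(ii)$, make $S$ convex for $\xi_+$, with boundary on Legendrian rulings. A boundary-parallel dividing arc would give a bypass in $X$ along the slope $\lambda_i\ge t_i^++\alpha_i$. By (C6), it would thicken $V_i$ to a standard neighbourhood with framing $t_i^++\alpha_i\le c_i$, against the choice of the pair. So there is no such arc.

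For each region $R$ of $S$ cut along its dividing set, let $c(R)$ be the number of dividing arcs in $\partial R$. By (C2) and the previous paragraph, $\chi(R)-\frac12c(R)\le0$. These numbers add up to $\chi(S)$. Every arc borders one positive and one negative region, so their signed sum is $\chi(S_+)-\chi(S_-)$. By (C5) and (C6),
\[
|\langle a,S\rangle|=|\chi(S_+)-\chi(S_-)|\le-\chi(S).
\]

Case $(iii)$ is the same, with $\xi_-$ in place of $\xi_+$.
\end{proof}

\begin{corollary}\label{cor: knots}
Let $M$ be the $p/q$-surgery on a knot of genus $g\ge1$ in $S^3$, let $\mu$ be the meridian of the knot, and let $qq^*\equiv1\pmod p$. The Euler class of a taut foliation of $M$ is either $a\mu$ with $|a|\le 2g-1$, or $(a\pm q^*)\mu$ with $a$ odd and $|a|\le2g-1$. In particular, it takes at most $8g-1$ values.
\end{corollary}
\begin{proof}
The core represents $\pm q^*\mu$ in $H_1(M)$. Apply Theorem \ref{thm: split} and evaluate on a Seifert surface of genus $g$.
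\end{proof}

\begin{example}[The Whitehead link]
Let $X$ be the exterior of the Whitehead link, with meridians $\mu_1$ and $\mu_2$. The relative Euler classes of taut foliations of $X$ were classified by Cigna \cite{Cig}, building on work of Gabai and Fan--Lai--Yu \cite{FLY}. They are the eight nonzero classes $a_1\mu_1+a_2\mu_2$ with $|a_i|\le1$.

Each component of the link bounds a once-punctured torus disjoint from the other component. Consider the $(p_1/q_1,p_2/q_2)$-surgery. By Theorem \ref{thm: split}, every taut foliation on it has Euler class $e_1\mu_1+e_2\mu_2$, where
\[
e_i\in\{0,\ \pm1,\ \pm1\pm q_i^*\}\subset\Z/p_i .
\]
This leaves at most $49$ classes, however large the $p_i$ are. The parity condition gives $A(X)\subset\{\pm\mu_1\pm\mu_2\}$. So on almost every surgery only the $16$ classes with $e_i=\pm1\pm q_i^*$ remain possible.
\end{example}

\section{Previous work on Euler classes and Dehn filling}\label{sec: previous}

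We now describe the earlier results closest to ours, first for foliations and then for contact structures.

\subsection{Foliations transverse to the cores}
Hu \cite{Hu} studied foliations of $X(p/q)$, for $X$ a homology solid torus, under the assumption that they meet the filling torus in meridian disks. She showed that the Euler class vanishes exactly when $aq\equiv1\pmod p$, where $a$ is the relative Euler number of the foliation in $X$. She deduced that the slopes admitting a taut foliation of this kind with Euler class zero are nowhere dense. Theorem \ref{thm: main} extends her necessary condition to foliations in arbitrary position.

\begin{corollary}
Fix a knot of genus $g\ge1$ in $S^3$. For $(p,q)$ outside a finite union of affine lines, if the $p/q$-surgery has a taut foliation with vanishing Euler class, then $aq\equiv1\pmod p$ for some odd $a$ with $|a|\le2g-1$.
\end{corollary}
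\begin{proof}
When $k=1$, the number $\theta(\alpha)|\alpha|$ is the distance from $\alpha$ to a finite union of rational lines. The integral points where it is at most $3C$ lie on finitely many affine lines. For the other slopes, Theorem \ref{thm: main} gives $a\pm q^*\equiv0\pmod p$, and we may change the sign of $a$.
\end{proof}

Obstructions that apply to all taut foliations were known for particular manifolds. Boyer--Gordon--Hu--McCoy \cite{BGHM} exclude the zero class on infinite families of rational homology spheres, using Heegaard Floer homology for their hyperbolic examples. Fan--Lai--Yu \cite{FLY} exclude it on the Whitehead link exterior, and Xie \cite{Xie} on certain graph manifolds. The sets of multislopes realised by foliations of $X$ transverse to a given flow are studied by Massoni--Zung \cite{MZ}, also by means of contact structures of both signs.

\subsection{Non-thickenable solid tori}
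The strategy of Section \ref{sec: thickening} comes from the finiteness theorem of Colin--Giroux--Honda \cite{CGH}. They minimise the twisting of a contact structure along a triangulation, and show that most dividing arcs then lie in fibered prisms. Lemmas \ref{lemma: no bypass}, \ref{lemma: spiral} and \ref{lemma: loops} are versions of this idea in which the dividing slopes on the boundary are allowed to vary. The isotropy computation is modelled on Hatcher's theorem on boundary slopes \cite{Hat}.

The dividing slopes in Proposition \ref{prop: thickening} cannot be expected to stay bounded. Etnyre--Honda \cite{EH05} found solid tori around the right-handed trefoil which cannot be thickened, with slopes $\mu+n\lambda$ for arbitrarily large $n$. These slopes remain at bounded distance from the line $\R\lambda$.

Finally, comparing the Legendrian representatives of a knot in a positive and in a negative contact structure is central to the work of Dynnikov--Prasolov on links in $S^3$ \cite{DP}.

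\section{Taut foliations with vanishing Euler class}\label{sec: zero}

If the right-hand side of (\ref{eq: main}) vanishes, then some framings of the cores add up, with signs, to a bounded class in $H_1(X)$. This forces them to be short.

\begin{lemma}\label{lemma: zero}
There is a constant $R$, independent of $\alpha$, such that $X(\alpha)$ has no taut foliation with vanishing Euler class if $\theta(\alpha)\ell(\alpha)>R$.
\end{lemma}
\begin{proof}
Take $R\ge3C$, so that Theorem \ref{thm: main} applies, and suppose $e(\mc F)=0$. The kernel of $\iota$ is generated by the $\alpha_i$. So there are framings $t_i$ such that the vector $v=(\pm t_1,\dots,\pm t_k)$ maps to an element of $A(X)$. As $A(X)$ is finite, $v$ is at bounded distance from $L_0$. It is also within $\sqrt k$ of $\Lambda_\alpha$, because $\dist(t_i,\R\alpha_i)=1/|\alpha_i|$. By (\ref{eq: angle}), the number $\theta(\alpha)\ell(\alpha)\le\theta(\alpha)|v|$ is bounded independently of $\alpha$.
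\end{proof}

\begin{theorem}\label{thm: zero}
Fix $n\ge1$. For almost every $\alpha$, no cover of $X(\alpha)$ of degree at most $n$ has a taut foliation with vanishing integral Euler class.
\end{theorem}
\begin{proof}
It is enough to consider connected covers. Such a cover has the form $X'(\alpha')$, where $X'$ is one of the finitely many connected covers of $X$ of degree at most $n$. Each boundary torus $T_j'$ of $X'$ covers some $T_{i(j)}$, and $\alpha_j'$ is a lift of $\alpha_{i(j)}$. The manifold $X'$ satisfies our standing assumptions, so Lemma \ref{lemma: zero} applies to it. We only need to repeat the proof of Lemma \ref{lemma: generic} for $\theta(\alpha')\ell(\alpha')$, regarded as a function of $\alpha$.

The covering map identifies $H_1(T_j';\R)$ with $H_1(T_{i(j)};\R)$, and multiplies the intersection form by a positive constant. Form the determinant $P$ using the vector $m_{i(j)}+z_{i(j)}l_{i(j)}$ on each $T_j'$. The computation (\ref{eq: positive}) again shows that $P(\sqrt{-1},\dots,\sqrt{-1})\ne0$. So $\theta(\alpha')$ is a continuous function of the directions of the $\alpha_i$, and it vanishes on a set of measure zero.

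Moreover, a framing on $T_j'$ projects to a class whose intersection number with $\alpha_{i(j)}$ is nonzero and at most $n$ in absolute value. So a bound on $\ell(\alpha')$ confines some $\alpha_i$ to finitely many lines. We conclude as in Lemma \ref{lemma: generic}.
\end{proof}

\begin{corollary}\label{cor: class one}
Suppose that $X$ is hyperbolic and $b_1(X)>k$. For almost every $\alpha$, the filling $X(\alpha)$ is a closed hyperbolic manifold with positive first Betti number, and the following hold:
\begin{itemize}
\item[(a)] it has taut foliations, but none with vanishing integral Euler class;
\item[(b)] some class in $2H^2(X(\alpha);\Z)$ of dual Thurston norm one is not the Euler class of a taut foliation.
\end{itemize}
\end{corollary}
\begin{proof}
Almost every filling is hyperbolic by Thurston's Dehn filling theorem, and $b_1(X(\alpha))\ge b_1(X)-k$. By \cite{Gab}, there is a taut foliation with a compact leaf. Its Euler class $e_0$ is even and has norm one. Part (a) now follows from Theorem \ref{thm: zero}.

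If $\theta(\alpha)>0$, then $L_0$ and $\Lambda_\alpha$ span $H_1(\partial X;\R)$, so $[K_1]$ has finite order $N$. For a framing $t$ of $K_1$, there is then a nonzero integral vector $Nt+\sum_in_i\alpha_i$ in $L_0$. Its distance from $\Lambda_\alpha$ is $N/|\alpha_1|$, and (\ref{eq: angle}) gives $3N\ge\theta(\alpha)|\alpha_1|$. By Lemma \ref{lemma: generic}, we have $N>2^{k+1}|A(X)|$ for almost every $\alpha$.

The classes $e_0+2j[K_1]$, with $j\in\Z$, are all even and of norm one, and there are at least $N/2$ of them. By Theorem \ref{thm: main intro}, at most $2^k|A(X)|$ are realised.
\end{proof}

\end{document}
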